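\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bF}{\bm{F}}\newcommand{\bG}{\bm{G}}\newcommand{\bH}{\bm{H}}
\newcommand{\bL}{\bm{L}}\newcommand{\bM}{\bm{M}}\newcommand{\bN}{\bm{N}}
\newcommand{\bQ}{\bm{Q}}\newcommand{\bR}{\bm{R}}\newcommand{\bU}{\bm{U}}
\newcommand{\bV}{\bm{V}}\newcommand{\bX}{\bm{X}}\newcommand{\bY}{\bm{Y}}
\newcommand{\bZ}{\bm{Z}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\oo}{{}^{\circ}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Ad}{Ad}
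\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\sys}{sys}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Counting on arbitrary orbits]{Counting points on arbitrary orbits of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of a linear algebraic $\Q$-group and $v$ a rational vector in a representation. We study the number $\cN(T)$ of points of $\Gamma v$ of norm at most $T$, with no hypothesis on the group, the stabilizer or the norm. We prove that $T^{a-\ep}\ll\cN(T)\ll T^a(\log T)^b$ for a rational $a$ and an integer $b$, and that the smoothed count divided by $T^a(\log T)^b$ equals, up to $o(1)$, a sum of averages along orbits of real split tori. For large stabilizers, of finite covolume or not, we deduce $\cN(T)\sim cT^a(\log T)^b$. This covers all affine symmetric varieties and all semisimple adjoint orbits of semisimple groups. In general the tori cannot be removed. We give closed orbits of semisimple groups whose count oscillates, and others whose order of magnitude depends on the continued fraction of a cubic irrational.
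\end{abstract}

\maketitle
\tableofcontents

\section*{Convention}

Algebraic groups are linear and are written in bold. The corresponding Roman letter stands for the identity component of the group of real points. If $\bL$ is a connected $\Q$-group, $\oo\bL$ is the identity component of the common kernel of its $\Q$-characters. It is the largest connected $\Q$-subgroup of $\bL$ without non-trivial $\Q$-characters.

\begin{defi}
A \textbf{counting datum} $(\bG,\Gamma,\bV,v)$ is made of
\begin{itemize}
\item a connected $\Q$-group $\bG$ with $\bG=\oo\bG$;
\item an arithmetic subgroup $\Gamma\leq\bG(\Q)$ contained in $G$;
\item a $\Q$-representation $\bV$ of $\bG$ and a vector $v\in\bV(\Q)$ with $\Gamma v$ infinite.
\end{itemize}
\end{defi}

The conditions on $\bG$ and $\Gamma$ cost nothing. An arithmetic subgroup of any $\Q$-group has a subgroup of finite index of this kind, so each of its orbits is a finite union of orbits of such a subgroup.

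We fix an embedding $\bG\subset\SL_n$ with $\Gamma\subset\SL_n(\Z)$, and put $\Gamma_L:=\Gamma\cap L$. We let $\bH$ be the identity component of the stabilizer of the \emph{line} $\Q v$. Then $\oo\bH$ fixes $v$. The group $\Gamma_0:=\Gamma\cap\oo H$ is a lattice in $\oo H$ by \cite{BHC}, and it has finite index in the stabilizer $\Gamma_v$.

A $\Q$-subgroup $\bL\leq\bG$ is \textbf{observable} if it is the stabilizer of a rational vector in a $\Q$-representation. Equivalently, every $\Q$-representation of $\bL$ is contained in one of $\bG$. This property is transitive, passes to identity components, holds for groups without $\Q$-characters, and makes $L/\Gamma_L\to G/\Gamma$ proper (see \cite[Section 1]{Zha21} and \cite{Gro}).

The field of real algebraic numbers is $\F$. For a subspace $E$ of a representation, $w_E$ is a generator of its top exterior power, rational if $E$ is. For $g\in G$, $\sys(g)$ is the length of a shortest non-zero vector of $g\Z^n$. Estimates involving $T$ are meant for large $T$.

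\section{Introduction}

Take a counting datum and a norm on $\bV(\R)$. How does
\[
\cN(T):=\#\{x\in\Gamma v:\ \|x\|\leq T\}
\]
grow? The integral points on a closed orbit of a reductive group form finitely many $\Gamma$-orbits, so this question contains the problem of counting integral points on affine homogeneous varieties. Duke--Rudnick--Sarnak \cite{DRS} and Eskin--McMullen \cite{EM} solved it for symmetric stabilizers without $\Q$-characters. The count is then proportional to a volume, which is asymptotic to $cT^a(\log T)^b$ (see \cite{Mau,GOS,CLT}). Eskin--Mozes--Shah \cite{EMS} used unipotent flows to treat other stabilizers without $\Q$-characters, provided that the norm balls do not focus on intermediate subgroups. Zhang \cite{Zha20,Zha24} analysed focusing for reductive stabilizers that have no $\Q$-characters and are large in $\bG$.

If the stabilizer has $\Q$-characters, its orbit in $G/\Gamma$ has infinite volume and the count need not follow the volume. The known cases include ternary quadrics \cite{OS,KK}, matrices with a given characteristic polynomial \cite{SZ,Zha19,CD,LSZ} and split regular classes in $\mathfrak{sp}_{2N}$ \cite{Zha21}. In \cite{Zha21}, which is our starting point, Zhang classified the limits of translates of the homogeneous measure of any observable subgroup. To count, one must also know how often each limit occurs. For large reductive stabilizers of infinite covolume, \cite{Zha24} obtains a weighted count, and the extension of its method to infinite measures is proposed in \cite{Zha26}. For small stabilizers the intermediate subgroups come in infinite families. To our knowledge even the existence of $\lim\log\cN(T)/\log T$ was not known in general.

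\subsection{Main theorem and its refinements}

\begin{thm}\label{main}
For every counting datum there exist $a\in\Q_{\geq0}$ and $b\in\Z_{\geq0}$ with the following properties.
\begin{enumerate}
\item For every norm and every $\ep>0$,
\[
T^{a-\ep}\ll\cN(T)\ll T^a(\log T)^b .
\]
\item There are finitely many pairs $\bN_j\trianglelefteq\bL_j$ of connected observable $\Q$-subgroups of $\bG$, simplices $\Delta_j$ of dimension $b$, and affine maps $A_j$ from $\Delta_j$ to the Lie algebra of an $\R$-split torus of $\bL_j$, such that for every $\varphi\in C_c(\bV(\R))$,
\[
\frac{1}{T^a(\log T)^b}\sum_{x\in\Gamma v}\varphi(x/T)
=\sum_j\int_{\Delta_j}\Psi_j\big(e^{(\log T)A_j(\theta)}\big)\,d\theta+o(1).
\]
Here $\Psi_j$ is a continuous function on $L_j/N_j\Gamma_{L_j}$ that vanishes at infinity. It is given in terms of $\varphi$ by \eqref{Psi}.
\end{enumerate}
\end{thm}

We next say how to find $a$ and $b$. Let $\cE$ be a finite set of non-zero rational weight vectors of $\bH$ in $\Q$-representations of $\bG$. Following the definition of the polytopes in \cite{SZ,Zha21}, put
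\[
B_T(\cE,\ep):=\{g\in G/\oo H:\ \|gv\|\leq T,\ \|gw\|\geq\ep\ \text{for all } w\in\cE\}.
\]

\begin{thm}\label{volume}
There is a finite set $\cE_0$ of such vectors so that, for every $\cE\supset\cE_0$ and all small $\ep>0$, the invariant volume of $B_T(\cE,\ep)$ is $\asymp T^a(\log T)^b$. In particular $(a,b)$ depends only on $\bG$ and $v$.
\end{thm}

The tori in Theorem \ref{main} can be chosen to centralize any given connected reductive $\Q$-subgroup of $\bH$. This leads to the following.

\begin{thm}\label{large}
Let $\bR$ be a connected reductive $\Q$-subgroup of $\bH$ and $\bZ$ the identity component of its centralizer in $\bG$.
\begin{enumerate}
\item If $\oo\bZ$ contains no non-trivial $\Q$-split torus, then $\cN(T)\asymp T^a(\log T)^b$.
\item If every $\R$-split torus of $\oo\bZ$ lies in $\bR$, then the measures
\[
T^{-a}(\log T)^{-b}\sum_{x\in\Gamma v}\delta_{x/T}
\]
converge to a non-zero Radon measure on $\bV(\R)$. For every norm there is $c>0$ with $\cN(T)\sim cT^a(\log T)^b$.
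\end{enumerate}
\end{thm}

We prove no error term, and the lower bound in Theorem \ref{main} is ineffective. Outside the setting of Theorem \ref{large} we do not claim that the main term in Theorem \ref{main}(2) stays away from zero. Theorem \ref{example} below explains why.

\subsection{Examples and Applications}

\begin{coro}\label{closed}
Let $\bG$ be a connected semisimple $\Q$-group and $\bX$ a Zariski closed orbit in a $\Q$-representation with an integral structure. Suppose that $\bX(\Z)\neq\emptyset$ and that the connected stabilizer of a point contains the identity component of its own centralizer. Then for every norm,
\[
\#\{x\in\bX(\Z):\ \|x\|\leq T\}\sim cT^a(\log T)^b
\]
with $c>0$, $a\in\Q_{\geq0}$ and $b\in\Z_{\geq0}$. The condition on the stabilizer holds if it is symmetric or contains a maximal torus of $\bG$.
\end{coro}

Neither finite covolume nor non-focusing is assumed here. One might expect an asymptotic of this shape for all closed orbits of semisimple groups. That is false.

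\begin{thm}\label{example}
Let $\alpha\in\R$ be a totally real algebraic integer of degree $k\geq2$. There is a counting datum, with $\bG$ semisimple and simply connected and $\bG v$ closed with finite stabilizer, and a Euclidean norm, such that $T^{4-\ep}\ll\cN(T)\ll T^4$ and the following hold.
\begin{enumerate}
\item If $k=2$, then $\cN(T)\sim T^4\Phi(\log T)$ for a positive, continuous, non-constant periodic function $\Phi$.
\item $\cN(T)\gg T^4$ if and only if $\alpha$ has bounded partial quotients.
\end{enumerate}
\end{thm}

For $k\geq3$ it is a well-known open problem whether the partial quotients are bounded, and they are expected not to be. So the $\ep$ in Theorem \ref{main} should be necessary. In these examples the bound $\cN(T)\gg T^{4-\ep}$ is equivalent to Roth's theorem for $\alpha$. Thus Theorem \ref{main} needs a Diophantine input, and ours is Schmidt's subspace theorem.

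\subsection{Organization of the paper}

In Section \ref{secNondiv} we cut $G/\oo H$ into finitely many cones and find the faces along which lattices degenerate at most subexponentially. Resolution of singularities is used as in \cite{CLT,Zha24}, and the exterior power trick comes from \cite{Zha21}. Combining the subspace theorem with quantitative non-divergence is an idea of Breuillard--de Saxc\'e \cite{BdS}.

Section \ref{secEqui} describes the distribution in $G/\Gamma$ along these faces. Step I adapts the method of \cite{DM,Sha94,EMS}; compare also \cite{BSX}. Step II is the main new point. The subspace theorem singles out a rational subspace of a fixed representation, and $\bL$, $\bN$ and the torus are read off from it.

Theorems \ref{main} and \ref{volume} are proved in Section \ref{secCount}, Theorem \ref{large} in Section \ref{secRed}, and the remaining statements in Section \ref{secEx}.

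\section{Degrees and non-divergence}\label{secNondiv}

\subsection{Preliminaries}

A holomorphic function $f$ on a domain in $\C^k$ has \textbf{complexity} at most $D$ if $P(z,f(z))=0$ for a non-zero polynomial $P$ of degree at most $D$. This bound survives affine changes of variables, multiplication by constants and locally uniform limits (normalize $P$). Hence it also survives restriction to affine subspaces. By elimination, sums, products, derivatives and compositions of functions of bounded complexity have bounded complexity.

A sequence of maps $\psi_i$ from an open subset of $\R^k$ to $G$ is \textbf{tame} if each point has a complex neighbourhood to which the entries of $\psi_i$, for large $i$, extend holomorphically with bounded complexity. Estimates like the following are known (compare \cite{RY}).

\begin{lem}\label{remez}
Let $\mathcal U\subset\C^k$ be a domain and $B\subset\mathcal U\cap\R^k$ a closed ball.
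\begin{enumerate}
\item The functions on $\mathcal U$ of complexity at most $D$ with $\sup_B|f|=1$ form a compact set for locally uniform convergence.
\item If $\mathcal U$ contains the complex ball concentric with $B$ of ten times its radius, these functions satisfy $|\{p\in B:|f(p)|<\ep\}|\ll_{k,D}\ep^{1/D}|B|$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-constant function of complexity at most $D$ on a disc takes each value at most $D$ times. By Cartwright's theorem \cite[Theorem 2.3]{Hay}, it is bounded on compact sets in terms of its first $D+1$ Taylor coefficients. So the functions for which the largest of these coefficients has modulus one form a compact family not containing $0$. It follows that the supremum on a compact subset of the disc is at most a constant times the supremum on any given segment in it. Apply this one variable at a time, along a chain of polydiscs. Montel's theorem then gives (1).

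For (2), let $B$ be the unit ball and $|f(p_0)|=1$ with $p_0\in B$. Restrict $f$ to a real line through $p_0$, with arc length parameter $s$. By (1) it is bounded for complex $|s|\leq8$. It has at most $D$ zeros $s_j$ in $|s|<4$. The function $f/\prod(s-s_j)$ is bounded and has no zeros on $|s|<4$, and its modulus at $0$ is at least $4^{-D}$. By Harnack's inequality its modulus is bounded below on $|s|\leq2$. So $|f|<\ep$ on a subset of $[-2,2]$ of length $O(\ep^{1/D})$. Now integrate in polar coordinates about $p_0$.
\end{proof}

Thus tame sequences are uniformly good in the sense of Kleinbock--Margulis, and \cite[Theorem 5.2]{KM} reads as follows.

\begin{thm}\label{KM}
Let $(\psi_i)$ be tame and $B$ a small enough ball around a given point. There are $C,c>0$ such that the following holds for large $i$, $0<\eta\leq1/n$ and $0<\ep<1$. If $\sup_B\|\psi_iw\|\geq\eta$ for all non-zero $w\in\bigwedge^j\Z^n$ and all $j$, then
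\[
|\{p\in B:\ \sys(\psi_i(p))<\ep\eta\}|\leq C\ep^c|B|.
\]
\end{thm}

\begin{lem}\label{reduction}
There is $C>0$ such that every $g\in G$ can be written as $g=c\gamma$ with $\gamma\in\Gamma$ and $\|c\|\ll\sys(g)^{-C}$.
\end{lem}

\begin{proof}
For $\SL_n$ this is Minkowski reduction. Since $\bG$ is observable in $\SL_n$, it follows that $\|gw\|\gg\sys(g)^{C}$ for all non-zero $w$ in a rational lattice of any fixed $\Q$-representation of $\bG$, with $C$ depending on the representation.

Take a Levi decomposition $\bG=\bM\ltimes\bU$ over $\Q$. By reduction theory for $\bM$ \cite[13.1]{Bor} and compactness of $U/\Gamma_U$, we have $g=ksqu\gamma$. Here $k\in\bM(\R)$ and $u\in U$ are bounded, $s$ lies in a fixed $\Q$-split torus of $\bM$, $q$ lies in a finite subset of $\bM(\Q)$, and $\gamma\in\Gamma$. Apply the lower bound above to the representation $\pi:\bG\to\bM\subset\SL_n$ and the vectors $\pi(q\gamma)^{-1}e$, where $e$ runs through a rational eigenbasis of the torus. These vectors have bounded denominators. So all eigenvalues of $s$ have modulus $\gg\sys(g)^C$. As their product is $1$, the lemma follows.
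\end{proof}

We use the subspace theorem in parametric form. The next statement is \cite[Theorem 3]{BdS}, with the manifold there reduced to a point, in the case where the Harder--Narasimhan slopes are non-negative. See also \cite[Theorem 9.1]{FW}.

\begin{thm}\label{schmidt}
Let $U$ be a $\Q$-vector space with a lattice $U(\Z)$. Let $(a_\tau)$ be a one-parameter group acting on $U(\R)$ that is diagonal in a basis defined over $\F$. Put $\delta(E):=\lim_{\tau\to\infty}\tau^{-1}\log\|a_\tau w_E\|$, and assume $\delta(E)\geq0$ for all rational subspaces $E$. Then there is a largest rational subspace $U^0$ with $\delta(U^0)=0$. There is $c>0$ such that for every $\ep>0$ and all large $\tau$,
\[
\|a_\tau w\|\geq e^{-\ep\tau}\quad(w\in U(\Z)\setminus\{0\}),\qquad
\|a_\tau w\|\geq e^{c\tau}\quad(w\in U(\Z)\setminus U^0).
\]
\end{thm}

\subsection{A fixed representation}

Let $\cH$ be the countable class of connected $\Q$-subgroups of $\SL_n$ that are generated over $\C$ by unipotent elements. Equivalently, they have no non-trivial characters over $\C$. Each $\bF\in\cH$ is the Zariski closure of the image of a map $(s_j)\mapsto\prod_{j\leq n^2}\exp(s_jY_j)$ with $Y_j$ nilpotent. So its degree is bounded in terms of $n$, and it is cut out by polynomials of bounded degree (compare \cite{LMMS}). Let $\cP$ be the space of all polynomials in the matrix entries up to that degree. If $E\subset\cP$ consists of those vanishing on $\bF$, then $\bF$ is the stabilizer of $w_E$ under translation. Put
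\[
W_1:=\textstyle\bigwedge^\bullet\Q^n,\qquad W:=\bigwedge^\bullet(W_1\oplus\mathfrak{sl}_n\oplus\cP),
\]
with the natural lattice $W(\Z)$. Then $W$ contains the trivial representation, $W_1$, $\bigwedge^\bullet W_1$ and $\bigwedge^\bullet\mathfrak{sl}_n$. \emph{Every member of $\cH$ is the stabilizer of a vector in $W(\Z)$.}

\subsection{Charts and cones}

Let $d:=\dim G/\oo H$. For $t\in\R^d_{\geq0}$ write $z=(e^{-t_1},\dots,e^{-t_d})$.

\begin{lem}\label{charts}
There are finitely many maps $\sigma:\R^d_{\geq0}\to G$, called \textbf{charts}, each with vectors $\lambda,\kappa\in\Z^d$ and continuous functions $\xi,\rho$ on $[0,1]^d$, such that:
\begin{enumerate}
\item each entry of $\sigma$ is a Laurent monomial in $z$ times an algebraic function that is holomorphic near the closed unit polydisc and has Taylor coefficients in $\F$;
\item $\sigma(t)v=e^{\la\lambda,t\ra}\xi(z)$, and $\xi$ has no zero;
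\item $\rho>0$ on $[0,1)^d$, and for every measurable $\Phi\geq0$,
\[
\int_{G/\oo H}\Phi=\sum_{\sigma}\int_{\R^d_{\geq0}}\Phi(\sigma(t))\,e^{\la\kappa,t\ra}\rho(z)\,dt .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By semialgebraic choice there is a set $\Sigma\subset G$, semialgebraic over $\F$, that meets each coset of $\oo H$ exactly once. It has dimension $d$. The invariant measure is given on $\Sigma$ by the pull-back of an invariant algebraic volume form on $\bG/\oo\bH$. Subsets of smaller dimension are null.

Take a $d$-dimensional irreducible component of the Zariski closure of $\Sigma$. By Hironaka's theorem, a dense open subset of it has the form $\bX\setminus\bY$, where $\bX$ is smooth and projective over $\F$ and $\bY$ is a simple normal crossing divisor. We may arrange that $\bX\setminus\bY$ misses the other components, that the volume form has no zero on it, and that $\Sigma$ meets its real points in an open and closed set. We may also arrange that the coordinates of $gv$ generate an invertible fractional ideal on $\bX$.

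Cover the compact manifold $\bX(\R)$ by finitely many coordinate boxes $(-1,1)^d$. We choose the coordinates to be rational functions over $\F$ that are valid near the closed unit polydisc, with $\bY$ contained in the union of the coordinate hyperplanes. Take a continuous partition of unity whose members are positive exactly on these boxes. The orthants of the boxes that lie in $\Sigma$ give the charts, after changes of sign.
\end{proof}

The lemma remains true if we subdivide $\R^d_{\geq0}$ into rational simplicial cones and parametrize each by integral generators, because this is a monomial substitution in $z$.

Fix a chart, and order $\Z^d$ coordinatewise. In any $\Q$-representation of $\bG$ we have an absolutely convergent expansion $\sigma(t)=\sum_m e^{\la m,t\ra}\sigma_m$. The exponents $m\in\Z^d$ are bounded above and the operators $\sigma_m$ are defined over $\F$.

\begin{defi}
The \textbf{degree} of a non-zero real vector $w$ in the direction $t\in\R^d_{\geq0}$ is
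\[
\deg_tw:=\max\{\la m,t\ra:\ \sigma_mhw\neq0\text{ for some }h\in H\}.
\]
\end{defi}

\begin{lem}\label{fan}
After subdividing the charts, we have $\deg_tw=\la m(w),t\ra$ for all non-zero $w\in W(\R)$, where $m(w)$ ranges over a finite totally ordered subset of $\Z^d$ containing $0$.
\end{lem}

\begin{proof}
For a subspace $E$, the set of $m$ with $\sigma_mHE\neq\{0\}$ has finitely many maximal elements, by Dickson's lemma. So outside finitely many proper subspaces of $E$, $\deg_tw$ is the maximum of one fixed finite set of integral linear forms. By induction on $\dim E$, finitely many forms suffice for all $w\in W(\R)$. Subdivide so that all their differences have constant sign on each cone. The value $0$ comes from the trivial representation.
\end{proof}

We assume from now on that this has been done. Then $m(w)$ is the largest exponent $m$ with $\sigma_mHw\neq\{0\}$. The subspaces $W^{\leq m}:=\{w:m(w)\leq m\}\cup\{0\}$ form an $H$-stable filtration. It is defined over $\F$, since $H\cap\bH(\Q)$ is Zariski dense in $\bH$.

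A \textbf{splitting} is a choice, in each $W^{\leq m}$, of a complement to the preceding step. We let $\sD(t)$ act on this complement by $e^{\la m,t\ra}$. Given a subspace $E$, we can choose the splitting so that $\sD(t)$ preserves $E$. We then define the linear form $\delta_t(E):=\log\det\sD(t)|_E$. It is the sum of the degrees of a basis of $E$ adapted to the filtration. Hence, for any splitting and all $t\in\R^d_{\geq0}$,
\begin{equation}\label{delta}
\|\sD(t)w_E\|\asymp e^{\delta_t(E)},\qquad \deg_tw_E\leq\delta_t(E).
\end{equation}

\subsection{Admissible faces}\label{faces}

\begin{defi}
An index $j$ is \textbf{admissible} if $m(w)_j\geq0$ for all non-zero $w\in W(\Q)$. The set of admissible indices is $J$.
\end{defi}

Fix a non-empty $I\subset J$ and regard $\R^I$ as a coordinate subspace of $\R^d$. For $t\in\R^I$, the notation $t\to\infty$ means that $t_j\to\infty$ for all $j\in I$. Put
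\[
\Omega:=\{p=(r,h)\in\R^d\times H:\ r_j>0\text{ for }j\notin I\},\qquad g_t(p):=\sigma(t+r)h .
\]
On a compact subset of $\Omega$, $g_t$ is defined for large $t$. As local coordinates on $\Omega$ we use the $e^{-r_j}$ together with algebraic local coordinates on $H$. Balls and the measure $dp$ refer to these. Then $(g_{t_i})$ is tame whenever $t_i\to\infty$.

Let $\theta\in\R^I_{>0}$ and let $w\neq0$ be a vector in any $\Q$-representation. As $\tau\to\infty$,
\begin{equation}\label{ray}
e^{-\tau\deg_\theta w}g_{\tau\theta}(p)w\longrightarrow\sum_{\la m,\theta\ra=\deg_\theta w}e^{\la m,r\ra}\sigma_mhw
\end{equation}
locally uniformly. The limit is a non-zero analytic function on the connected manifold $\Omega$.

\begin{lem}\label{compare}
For any splitting, $g_t(p)\sD(t)^{-1}$ converges in $\End W(\R)$ as $t\to\infty$, locally uniformly in $p$. For each ball $B\subset\Omega$ and all large $t$,
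\[
\sup_B\|g_tw\|\asymp\|\sD(t)w\|\qquad\text{uniformly in }t\text{ and }w\in W(\R).
\]
\end{lem}

\begin{proof}
Decompose $w=\sum w_\mu$, where $\sD(t)w_\mu=e^{\la\mu,t\ra}w_\mu$ for $t\in\R^I$. If $w_\mu\neq0$, then $m(w_\mu)|_I=\mu$. So $g_t(p)\sD(t)^{-1}w$ converges to
\[
\Theta(p)w:=\sum_\mu\ \sum_{m|_I=\mu}e^{\la m,r\ra}\sigma_mhw_\mu .
\]
Different $\mu$ involve different exponents, and the term $m=m(w_\mu)$ is not identically zero. Hence $w\mapsto\sup_B\|\Theta w\|$ is a norm, which gives the second assertion.
\end{proof}

\begin{prop}\label{nondiv}
Let $\theta\in\R^I_{>0}$.
\begin{enumerate}
\item Let $B\subset\Omega$ be a small ball and $\ep>0$. For large $\tau$ and at least half of the $p\in B$, we have $g_{\tau\theta}(p)=c\gamma$ with $\gamma\in\Gamma$ and $\|c\|\leq e^{\ep\tau}$.
\item $\deg_\theta w\geq0$ for every non-zero rational vector $w$ in every $\Q$-representation of $\bG$.
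\end{enumerate}
\end{prop}

\begin{proof}
If $E\subset W_1$ is rational, then $w_E\in W(\Q)$. So $\delta_\theta(E)\geq\deg_\theta w_E\geq0$ by \eqref{delta} and admissibility. Choose a splitting over $\F$ that preserves $W_1$, and apply Theorem \ref{schmidt} to $\sD(\tau\theta)$ on $W_1$. With Lemma \ref{compare}, this gives $\sup_B\|g_{\tau\theta}w\|\geq e^{-\ep'\tau}$ for any $\ep'>0$, large $\tau$ and all non-zero integral $w\in W_1$. Theorem \ref{KM} and Lemma \ref{reduction} now give (1).

For $w$ as in (2), the vectors $\gamma w$ have bounded denominators. So (1) yields $\sup_B\|g_{\tau\theta}w\|\gg e^{-C\ep\tau}$ with $C$ independent of $\ep$. Compare this with \eqref{ray} and let $\ep\to0$.
\end{proof}

\begin{lem}\label{orbit}
Let $w\neq0$ be a rational vector with $\deg_tw=0$ for all $t\in\R^I_{>0}$, and let $\bL$ be its connected stabilizer. Then $g_t(p)L$ converges in $G/L$ as $t\to\infty$, locally uniformly on an open conull subset of $\Omega$.
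\end{lem}

\begin{proof}
All exponents occurring in $g_tw$ satisfy $m|_I\leq0$. So $g_tw$ converges locally uniformly to an analytic function $w_\infty$. The boundary of $\bG w$ in its Zariski closure is a closed $\bG$-stable $\Q$-subvariety. As in \cite{Kem}, it is the zero set of an equivariant polynomial map $P$ to some $\Q$-representation. We have $P(w_\infty)=\lim g_tP(w)$. This is not identically zero, by \eqref{ray} and Proposition \ref{nondiv}(2).

Where $P(w_\infty)\neq0$, the limit lies in $\bG w$. It then lies in $Gw$, which is closed in the real points of $\bG w$. Finally $G/L\to Gw$ is a finite covering. The convergence lifts to $G/L$, because the product of a small ball with a tail $\{t\geq t_0\}$ is connected and maps into an evenly covered set.
\end{proof}

\begin{lem}\label{cone}
\begin{enumerate}
\item For $j\notin J$ there is a non-zero rational weight vector $w_j$ of $\bH$ with $\|\sigma(t)w_j\|\ll e^{-t_j}$ on $\R^d_{\geq0}$.
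\item For $j\in J$ we have $\lambda_j\geq0$. If $\lambda_j=0$, then $\kappa_j<0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $w\in W(\Q)$ with $m(w)_j<0$. Since $m(w)$ is comparable with $0$, we have $m(w)\leq0$. The span $E$ of $Hw$ is rational and lies in $W^{\leq m(w)}$. Take $w_j:=w_E$.

(2) Let $I=\{j\}$. Since $\deg_tv=\la\lambda,t\ra$, Proposition \ref{nondiv} gives $\lambda_j\geq0$. Suppose $\lambda_j=0$. Let $\bH'$ be the connected stabilizer of $v$; it is observable and $\oo\bH'=\oo\bH$. By Lemma \ref{orbit}, on some ball $g_t=c_th_t$ with $c_t$ bounded and $h_t\in H'$. Each $\Q$-character $\chi$ of $\bH'$ is the weight of a rational vector in a representation of $\bG$. By \eqref{ray} and Proposition \ref{nondiv}(2), $\chi(h_t)\gg1$ on a smaller ball for large $t$. Apply this to a basis of the $\Q$-characters and to their inverses. We find that $\sigma(t+r)$ stays bounded in $G/\oo H$ for all large $t$ and all $r$ in some ball. Bounded sets have finite volume, so Lemma \ref{charts}(3) forces $\kappa_j<0$.
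\end{proof}

\section{Admissible faces and equidistribution}\label{secEqui}

For $\bN\in\cH$ contained in $\bG$, let $\mu_N$ be the invariant probability measure on $N\Gamma/\Gamma$. We need Ratner's theorem \cite{Rat} together with Shah's description of orbit closures \cite[Proposition 3.2]{Sha91}.

\begin{thm}\label{ratner}
Let $\bM$ be a $\Q$-group, $\Lambda\leq M$ an arithmetic subgroup, and $U\leq M$ a one-parameter unipotent subgroup contained in no proper $\Q$-subgroup of $\bM$. Then $U\Lambda/\Lambda$ is equidistributed for the invariant probability measure on $M/\Lambda$.
\end{thm}

The same holds in a connected finite covering group of $M$, for a subgroup with arithmetic image. Indeed Ratner's theorem applies there too, and the orbit closure has full dimension.

\subsection{Step I}

\begin{prop}\label{stepI}
Let $\bN\leq\bG$ be a connected observable $\Q$-subgroup and $(\psi_i)$ a tame sequence on a non-empty open set $\mathcal O\subset\R^k$. Assume that
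\begin{itemize}
\item[(a)] $\psi_i(p)N$ converges locally uniformly to $\beta(p)\in G/N$;
\item[(b)] for each ball $B$, $\sup_B\|\psi_iw\|\to\infty$ uniformly over the $w\in W(\Z)$ not fixed by $\bN$.
\end{itemize}
Then $\bN\in\cH$, and for every $\Phi\in C_c(\mathcal O\times G/\Gamma)$,
\[
\int\Phi(p,\psi_i(p)\Gamma)\,dp\longrightarrow\iint\Phi(p,\beta(p)x)\,d\mu_N(x)\,dp .
\]
\end{prop}

\begin{proof}
We may work near one point $p_0$ and pass to subsequences. Let $w$ be a rational vector with stabilizer $\bN$. By (a) and Lemma \ref{remez}(1), $\psi_iw$ converges on a complex neighbourhood of $p_0$. Take a holomorphic algebraic local section $s$ of $g\mapsto gw$, real on real points, with $s(\beta(p_0)w)N=\beta(p_0)$. Near $p_0$ the maps $s(\psi_iw)$ converge, and $s(\psi_iw)^{-1}\psi_i$ is a tame sequence in $N$ that satisfies (b). So we may assume that $\psi_i$ takes values in $N$.

Fix a closed ball $B$ around $p_0$, so small that the $\psi_i$ are holomorphic on a much larger complex ball. Normalize $|B|=1$. By (b) and Theorem \ref{KM}, the images of $dp|_B$ under $p\mapsto(p,\psi_i(p)\Gamma_N)$ are tight. Here we use that $N/\Gamma_N$ maps properly to the space of lattices. Let $\mu=\int_B\delta_p\otimes\mu_p\,dp$ be a limit. Let $\bF_0\in\cH$ be a normal subgroup of $\bN$, of largest dimension, such that almost every $\mu_p$ is $F_0$-invariant. It suffices to prove $\bF_0=\bN$, so suppose otherwise. A bar denotes reduction modulo $F_0$. The group $\bar N=N/F_0$ is a finite cover of the identity component of $(\bN/\bF_0)(\R)$.

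\emph{Unipotent invariance.}
Suppose that all logarithmic derivatives $(\partial_j\bar\psi_i)\bar\psi_i^{-1}$ are bounded on $B$. By tightness there are then $\gamma_i\in\Gamma_N$ such that $\psi_i\gamma_i$ is bounded modulo $F_0$ on $B$. If $w\in W(\Z)$ has stabilizer $\bF_0$, the vectors $\gamma_iw$ violate (b). So for some $j$, along a subsequence,
\[
Y_i:=(\partial_j\bar\psi_i)\bar\psi_i^{-1}\quad\text{satisfies}\quad M_i:=\sup_B\|Y_i\|\to\infty .
\]
By Lemma \ref{remez}(1) we may assume that $Y_i/M_i$ converges on the complex ball to a non-zero function $X$ of bounded complexity. Continuous dependence for differential equations gives
\[
\bar\psi_i(p+se_j/M_i)\,\bar\psi_i(p)^{-1}\longrightarrow\exp(sX(p)).
\]
In a faithful representation of $\bN/\bF_0$ this holds locally uniformly for $s\in\C$. The limit is entire and algebraic in $s$, hence polynomial. So $X(p)$ is nilpotent. Since $dp|_B$ is asymptotically invariant under the shifts by $se_j/M_i$, almost every $\bar\mu_p$ is invariant under $\exp(\R X(p))$.

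Lift $X$ linearly to $\Lie N$. For $g\in N$, let $\bF(p,g)$ be the smallest $\Q$-subgroup that contains $\bF_0$ and whose Lie algebra contains $\Ad(g^{-1})X(p)$. It belongs to $\cH$. Choose $\bF$ of least dimension such that the image of $\{(p,g):\bF(p,g)=\bF\}$ has positive $\mu$-measure. Then $\bF\neq\bF_0$, because $X\neq0$ almost everywhere. Let $w_F\in W(\Z)$ be a primitive generator of the top exterior power of $\Lie\bF$. For $\gamma\in\Gamma_N$,
\begin{equation}\label{wedge}
X(p)\wedge g\gamma w_F=0\iff\bF(p,g)\subset\gamma\bF\gamma^{-1}.
\end{equation}

\emph{Linearization.}
We claim that $\bN$ fixes $w_F$. Suppose not. For $R,\delta>0$ and $q\in\Gamma_Nw_F$ put, using sup norms,
\[
f_q(p,g):=\max\big(\|gq\|/R,\ \|X(p)\wedge gq\|/\delta\big).
\]
Let $\mathcal U\subset B\times N/\Gamma_N$ be the open set where some $f_q$ is less than $1$. Given $0<\ep<1$, let $\cB$ be the closed set where $f_q,f_{q'}\leq1/\ep$ for some $q'\neq\pm q$. By the choice of $\bF$, we can fix $R$ and $\eta>0$ so that $\mu(\mathcal U)\geq2\eta$ for all $\delta$. As $\delta\to0$, the set $\cB$ decreases to a set on which $\dim\bF(p,g)<\dim\bF$, by \eqref{wedge}. That set is null. So for each $\ep$ we can choose $\delta$ with $\mu(\cB)<\eta$. As $\mathcal U\setminus\cB$ is open, the sets
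\[
E_i:=\{p\in B:\ (p,\psi_i(p)\Gamma_N)\in\mathcal U\setminus\cB\}
\]
have measure at least $\eta$ for large $i$.

For $p\in E_i$ choose $q$ with $f_q(p,\psi_i(p))<1$. Let $B_p$ be the largest open ball centred at $p$ on which $f_q(\cdot,\psi_i(\cdot))<1/\ep$. By (b), once $i$ is large no such ball contains $B$. So $B_p\subset3B$, and the supremum of this function on $B_p$ equals $1/\ep$. At a point of $E_i\cap B_p$ no vector other than $\pm q$ can have value below $1$, since that point avoids $\cB$. Hence $f_q<1$ there. Lemma \ref{remez}(2) gives $|E_i\cap B_p|\ll\ep^c|B_p|$, with $c>0$ and the implied constant independent of $\ep,\delta,q,i$. By the Besicovitch covering theorem $|E_i|\ll\ep^c$. This is a contradiction for small $\ep$, and the claim is proved.

\emph{Conclusion.}
Now $\bF$ is normal in $\bN$. So $X(p)\in\Lie F$ for a set of $p$ of positive measure, and by analyticity for all $p$. Thus $\bF(p,g)\subset\bF$ everywhere, with equality $\mu$-almost everywhere by minimality. Theorem \ref{ratner} and Birkhoff's theorem show that almost every $\bar\mu_p$ is $\bar F$-invariant. An $F_0$-invariant measure on $N/\Gamma_N$ is determined by its image modulo $F_0$. So $\mu_p$ is $F$-invariant, contrary to the choice of $\bF_0$.
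\end{proof}

\subsection{Step II}

Return to the setting of Section \ref{faces}. Let $\bR\leq\bH$ be a connected reductive $\Q$-subgroup, possibly trivial, with connected centralizer $\bZ$.

By \eqref{delta} and Proposition \ref{nondiv}(2), $\delta_\theta(E)\geq0$ for all rational $E\subset W$ and all $\theta\in\R^I_{>0}$. So Theorem \ref{schmidt} provides a largest rational subspace $W^0$ with $\delta_\theta(W^0)=0$. It does not depend on $\theta$, because a linear form that is non-negative on $\R^I_{>0}$ and vanishes at one point there vanishes on $\R^I$. It is stable under $H\cap\bH(\Q)$, hence under $\bH$. By Theorem \ref{schmidt} and Lemma \ref{compare}, for each such $\theta$ and each ball $B\subset\Omega$,
\begin{equation}\label{expand}
\inf_{w\in W(\Z)\setminus W^0}\ \sup_B\|g_{\tau\theta}w\|\longrightarrow\infty\qquad(\tau\to\infty).
\end{equation}

\begin{defi}
Let $\bL$ be the connected stabilizer of $w_{W^0}$ in $\bG$, let $\bN$ be the connected pointwise stabilizer of $W^0$, and let $\bQ$ be the identity component of $\bZ\cap\bL$.
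\end{defi}

The groups $\bL$ and $\bN$ are observable and normalized by $\bH$, and $\bN$ is normal in $\bL$.

\begin{prop}\label{torus}
There are a linear map $A$ from $\R^I$ to the Lie algebra of an $\R$-split torus of $\oo\bQ$, an open conull set $\Omega'\subset\Omega$, and a continuous map $\beta:\Omega'\to G/N$, such that
\[
g_t(p)\,e^{-A(t)}N\longrightarrow\beta(p)\qquad(t\to\infty)
\]
locally uniformly on $\Omega'$. Moreover $\Ad e^{A(t)}$ stays bounded, as $t\to\infty$, on the image of $\Lie H$ in $\End W^0$.
\end{prop}

\begin{proof}
Since $\bR$ is reductive, we can choose a splitting for which $\sD(t)$ preserves $W^0$ and commutes with $R$. We restrict $\sD(t)$ to $W^0$, where it has determinant one for $t\in\R^I$. Let $\bM\leq\SL(W^0)$ be the image of $\bL$. Then $L/N\to M$ is a finite covering.

We have $0\leq\deg_tw_{W^0}\leq\delta_t(W^0)=0$ on $\R^I_{>0}$. By Lemma \ref{orbit}, locally on an open conull set $\Omega'$ we can write $g_t=c_tl_t$, with $c_t$ convergent in $G$ and $l_t\in L$. By Lemma \ref{compare} the operators $l_t\sD(t)^{-1}$ on $W^0$ converge. They have determinant one, so they converge in $\SL(W^0_\R)$.

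We now move $\sD(t)$ into $M$ by a slice argument (compare \cite{BMRT}). Let $o$ be the base point of $\SL(W^0_\R)/M$. Using one point $p\in\Omega'$, we see that $\sD(t)o$ converges to some $o'$. This point is fixed by all $\sD(s)$, $s\in\R^I$. The group $R$ acts on $\SL(W^0_\R)/M$ by conjugation. It fixes each $\sD(t)o$, hence also $o'$. Choose a complement $\mathfrak c$ to the Lie algebra of the stabilizer of $o'$ that is stable under $R$ and all $\sD(s)$. For large $t$ there is a unique small $Y_t\in\mathfrak c$ with $\sD(t)o=\exp(Y_t)o'$, and $Y_t\to0$. Uniqueness shows that $Y_t$ is fixed by the elements of $R$ near the identity, hence by $R$. It also shows that $Y_{t+s}=\Ad(\sD(s))Y_t$ for small $s$. Thus $Y_t=\Ad(\sD(t))Y$ for a fixed $Y$.

Put $u:=\exp Y$. Then $u$ commutes with $R$, $o=uo'$, and $\sD(t)u\sD(t)^{-1}\to1$. So $\sD'(t):=u\sD(t)u^{-1}$ fixes $o$, that is, it lies in $M$. It commutes with $R$, and
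\[
\sD(t)\sD'(t)^{-1}\longrightarrow u^{-1}.
\]
Consequently $l_t\sD'(t)^{-1}$ converges in $M$, locally uniformly on $\Omega'$.

Let $\bM'$ be the connected centralizer of $\bR$ in $\bM$. Taking $\bR$-invariants in Lie algebras shows that $\bQ\to\bM'$ is onto. So the $\R$-split torus $\sD'$ lifts to $e^{A(t)}$, with $A$ a linear map to the Lie algebra of an $\R$-split torus of $\bQ$. For any such lift, $l_te^{-A(t)}$ converges in the finite cover $L/N$ of $M$, by connectedness as in Lemma \ref{orbit}. This gives the limit $\beta$.

It remains to move $A$ into $\oo\bQ$. The group $\bQ\bN$ is the connected stabilizer in $\bL$ of finitely many rational elements of $\End W^0$, namely a basis of the image of $\Lie\bR$. So it is observable in $\bG$. Hence a $\Q$-character $\chi$ of $\bM'$ is the weight of $\bQ\bN$ on some rational vector $w$, and $\|g_tw\|\asymp\chi(\sD'(t))$. By \eqref{ray} and Proposition \ref{nondiv}(2), $\chi(\sD'(t))\geq1$ on $\R^I_{>0}$. The same applies to $\chi^{-1}$. Therefore $\sD'$ lies in $\oo\bM'$, which is the image of $\oo\bQ$, and we may choose the lift there.

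For the last assertion, $H$ preserves the filtration. So $\Ad\sD(t)$, and therefore $\Ad\sD'(t)$, is bounded on the image of $\Lie H$.
\end{proof}

If $\bN\notin\cH$, we set $\mu_N:=0$.

\begin{prop}\label{stepII}
Let $\theta\in\R^I_{>0}$ and $\Phi\in C_c(\Omega'\times G/\Gamma)$. As $\tau\to\infty$,
\[
\int\Phi(p,g_{\tau\theta}(p)\Gamma)\,dp-\iint\Phi\big(p,\beta(p)e^{\tau A(\theta)}x\big)\,d\mu_N(x)\,dp\longrightarrow0 .
\]
If $e^{\tau A(\theta)}$ does not tend to infinity in $L/N\Gamma_L$, then $\bN\in\cH$.
\end{prop}

\begin{proof}
Let $\tau_i\to\infty$ and $a_i:=e^{\tau_iA(\theta)}$. It suffices to find a subsequence along which the difference tends to zero. If $a_i\to\infty$ in $L/N\Gamma_L$, then the sets $a_iN\Gamma/\Gamma$ leave every compact subset of $G/\Gamma$, since $\bL$ is observable. By Proposition \ref{torus} both integrals then vanish for large $i$.

Otherwise we may assume that $a_i\gamma_iN\to lN$ in $L/N$, with $\gamma_i\in\Gamma_L$. The sequence $\psi_i:=g_{\tau_i\theta}\gamma_i$ is tame, and $\psi_iN\to\beta l$. The $\gamma_i$ preserve $W(\Z)\setminus W^0$, and this set contains every integral vector not fixed by $\bN$. So \eqref{expand} gives condition (b) of Proposition \ref{stepI}. Hence $\bN\in\cH$, and the first integral tends to $\iint\Phi(p,\beta(p)lx)\,d\mu_N(x)\,dp$. So does the second, because $\gamma_i\mu_N=\mu_N$.
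\end{proof}

\section{Polytopes and counting}\label{secCount}

In this section we prove Theorems \ref{main} and \ref{volume}. From now on $\tau=\log T$.

\subsection{Reduction of the counting problem}

Take a non-negative $\zeta\in C_c(G)$ with integral $1/[\Gamma_v:\Gamma_0]$. For $\varphi\in C_c(\bV(\R))$ put
\[
f(g\Gamma,y):=\sum_{c\in g\Gamma}\zeta(c)\varphi(c^{-1}y).
\]
Then $f\in C_c(G/\Gamma\times\bV(\R))$, and unfolding gives the exact identity
\begin{equation}\label{unfold}
\begin{aligned}
\int_{G/\Gamma_0}f(g\Gamma,gv/T)\,dg
&=\int_{G/\Gamma_0}\sum_{\gamma\in\Gamma}\zeta(g\gamma^{-1})\varphi(\gamma v/T)\,dg\\
&=\sum_{x\in\Gamma v}\varphi(x/T).
\end{aligned}
\end{equation}

Write $H=S\cdot\oo H$, with $S$ the identity component of a $\Q$-split torus. Right translation by $s\in S$ multiplies the measure on $G/\oo H$ by a constant. We average over $s$ in a compact neighbourhood of the identity. By Lemma \ref{charts}(3), for measurable $\Phi\geq0$,
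\begin{equation}\label{fubini}
\int_{G/\Gamma_0}\Phi=\sum_\sigma\int_{\R^d_{\geq0}}\int_{H/\Gamma_0}\Phi(\sigma(t)h)\,d\nu(h)\,e^{\la\kappa,t\ra}\rho(z)\,dt .
\end{equation}
Here $\nu$ is a finite, absolutely continuous, left $\oo H$-invariant measure. Its density is bounded below near the identity, and its support has compact image in $H/\oo H$. We also view $\nu$ as a measure on a fundamental domain in $H$.

Write $hv=\chi(h)v$. The contribution of a chart to \eqref{unfold} is
\[
\mathcal I(T)=\iint f\big(\sigma(t)h\Gamma,\ e^{\la\lambda,t\ra-\tau}\chi(h)\xi(z)\big)\,d\nu(h)\,e^{\la\kappa,t\ra}\rho(z)\,dt .
\]
Where the integrand is non-zero, $\sigma(t)h\Gamma$ lies in a fixed compact set. So the vectors of Lemma \ref{cone}(1) satisfy $\|\sigma(t)w_j\|\asymp\|\sigma(t)hw_j\|\gg1$. Hence, for some $C>0$ depending on $f$, the variable $t$ lies in the polyhedron
\[
\cP_\tau:=\{t\in\R^d_{\geq0}:\ \la\lambda,t\ra\leq\tau+C,\ \ t_j\leq C\text{ for }j\notin J\}.
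\]

\subsection{The exponents}

Define $a$ to be the maximum of $0$ and the numbers $\kappa_j/\lambda_j$, over all charts and all $j\in J$ with $\lambda_j>0$. For each chart put
\[
I:=\{j\in J:\kappa_j=a\lambda_j\},\qquad
\Delta:=\{\theta\in\R^I_{\geq0}:\ \la\lambda,\theta\ra\leq1,\ \la\kappa,\theta\ra=a\}.
\]
By Lemma \ref{cone}(2), $\lambda_j>0$ on $I$ and $\kappa_j<a\lambda_j$ on $J\setminus I$. The simplex $\Delta$ has dimension $|I|-1$ if $a>0$, and $|I|$ if $a=0$. Define $b$ to be the largest of these dimensions.

If $\Delta$ is empty, then $a>0$ and $I=\emptyset$. For $a'<a$ close to $a$,
\[
\int_{\cP_\tau}e^{\la\kappa,t\ra}dt\ll T^{a'}\int_{\cP_\tau}e^{\la\kappa-a'\lambda,t\ra}dt\ll T^{a'} .
\]
Such charts are negligible.

Now let $b':=\dim\Delta\geq0$. Let $\Pi$ be the affine span of $\Delta$ and $\Pi_0$ the linear space parallel to it. Thus $\Pi=\{\theta\in\R^I:\la\lambda,\theta\ra=1\}$ if $a>0$, and $\Pi=\R^I$ if $a=0$. Fix a linear projection $\R^d\to\Pi_0$ and a cube of volume one in $\Pi_0$. Let $\cR$ be the set of $r\in\R^d$ that project into this cube and satisfy
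\[
r_j>0\ \ (j\notin I),\qquad r_j\leq C\ \ (j\notin J),\qquad\text{and, if }a>0,\quad\la\lambda,r\ra\leq C .
\]
Put $\Delta_{\tau,r}:=\{\theta\in\Pi:\tau\theta+r\in\cP_\tau\}$. By Fubini's theorem, for measurable $\Phi\geq0$,
\begin{equation}\label{slice}
\int_{\cP_\tau}\Phi(t)e^{\la\kappa,t\ra}dt
=T^a\tau^{b'}\int_{\cR}\int_{\Delta_{\tau,r}}\Phi(\tau\theta+r)\,d\theta\ e^{\la\kappa,r\ra}dr .
\end{equation}
We note three facts.
\begin{itemize}
\item The function $e^{\la\kappa,r\ra}$ is integrable on $\cR$. Indeed
\[
\la\kappa,r\ra=a\la\lambda,r\ra+\sum_{j\notin I}(\kappa_j-a\lambda_j)r_j,
\]
and the $r_j$ with $j\notin I$, together with $\la\lambda,r\ra$ if $a>0$, are coordinates on $\R^d/\Pi_0$.
\item The volume of $\Delta_{\tau,r}$ is bounded uniformly in $r$ and $\tau\geq1$, because $t_j=O(\tau)$ on $\cP_\tau$ for $j\in I$.
\item For fixed $r$, the volume of the symmetric difference of $\Delta_{\tau,r}$ and $\Delta$ tends to zero.
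\end{itemize}
The first two give
\begin{equation}\label{upper}
\int_{\cP_\tau}e^{\la\kappa,t\ra}dt\ll T^a\tau^{b'} .
\end{equation}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\varphi\geq0$ equal to $1$ on the unit ball. Then \eqref{unfold} and \eqref{upper} give $\cN(T)\ll T^a\tau^b$. Since $\Gamma v$ is infinite, $(a,b)\neq(0,0)$. Call a chart \textbf{dominant} if $\dim\Delta=b$. Such a chart has $I\neq\emptyset$, and the relative interior of $\Delta$ lies in $\R^I_{>0}$. The other charts contribute $o(T^a\tau^b)$.

Consider a dominant chart and an arbitrary $\varphi$. Let $z_r$ have coordinates $0$ for $j\in I$ and $e^{-r_j}$ for $j\notin I$. On $\cR\times H\subset\Omega$ define a finite measure $\omega$ and a function $y$ by
\[
d\omega(p):=e^{\la\kappa,r\ra}\rho(z_r)\,dr\,d\nu(h),\qquad
y(p):=\begin{cases}e^{\la\lambda,r\ra}\chi(h)\xi(z_r)&\text{if }a>0,\\ 0&\text{if }a=0.\end{cases}
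\]
If $a=0$, note that $\la\lambda,\theta\ra<1$ in the interior of $\Delta$. By \eqref{slice}, the three facts above, uniform continuity of $f$ and dominated convergence,
\[
\frac{\mathcal I(T)}{T^a\tau^b}=\int_\Delta\int f\big(g_{\tau\theta}(p)\Gamma,y(p)\big)\,d\omega(p)\,d\theta+o(1),
\]
where the integrand is read as zero if $g_{\tau\theta}(p)$ is undefined. Let $\bL,\bN,A,\beta$ be attached to $I$ by Step II, and for $l\in L$ put
\begin{equation}\label{Psi}
\Psi(l):=\iint f\big(\beta(p)lx,\ y(p)\big)\,d\mu_N(x)\,d\omega(p).
\end{equation}
This is a function on $L/N\Gamma_L$. By dominated convergence it is continuous, and it vanishes at infinity because $L/\Gamma_L\to G/\Gamma$ is proper.

Approximate the density of $\omega$ in $L^1$ by functions in $C_c(\Omega')$. For each $\theta$ in the relative interior of $\Delta$, Proposition \ref{stepII} shows that the inner integral above is $\Psi(e^{\tau A(\theta)})+o(1)$. Bounded convergence in $\theta$ and summation over the dominant charts prove (2).

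For the lower bound, fix a dominant chart, an interior $\theta$, and a small ball $B\subset\Omega$ on which $h$ is close to the identity. The set $\cB:=\{c\in G:\|c\|\leq T^\ep\}$ has volume $\ll T^{C'\ep}$, with $C'$ independent of $\ep$. By Proposition \ref{nondiv}(1), half of the $p\in B$ satisfy $g_{\tau\theta}(p)\in\cB\gamma$ for some $\gamma\in\Gamma$. Since $\|g_{\tau\theta}(p)v\|\ll T$, we have $\|\gamma v\|\leq T^{1+C'\ep}$ after enlarging $C'$. Apply \eqref{fubini} to the indicator function of the union of these sets $\cB\gamma\Gamma_0$. It gives
\[
T^a\ll T^{C'\ep}\,\cN(T^{1+C'\ep}).
\]
As $\ep$ is arbitrary, (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $\cE_0$ consist of the vectors $w_j$ of Lemma \ref{cone}(1), for all charts. If $\cE\supset\cE_0$, then in each chart $B_T(\cE,\ep)$ lies inside $\cP_\tau$ for a suitable $C$. This gives the upper bound.

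Take a dominant chart and an interior $\theta$. Each $w\in\cE$ is a rational weight vector. So \eqref{ray} and Proposition \ref{nondiv}(2) give $\liminf_\tau\|\sigma(\tau\theta+r)w\|>0$ for almost every $r$. For small $\ep$, all these lower limits exceed $\ep$ on a bounded set of pairs $(\theta,r)\in\Delta\times\cR$ of positive measure. On this set $\|\sigma(\tau\theta+r)v\|\leq C'T$. By \eqref{slice} and Fatou's lemma, $\Vol B_{C'T}(\cE,\ep)\gg T^a\tau^b$. The sets $B_T(\cE,\ep)$ involve neither $\Gamma$ nor the charts, which proves the last assertion.
\end{proof}

\section{Large reductive subgroups}\label{secRed}

In this section we prove Theorem \ref{large}. We carry out Step II with the given group $\bR$. For each dominant chart, $A$ then takes values in an $\R$-split torus of $\oo\bQ\subset\oo\bZ$.

\begin{proof}[Proof of Theorem \ref{large}(1)]
The group $\oo\bQ$ contains no non-trivial $\Q$-split torus, so its arithmetic quotients are compact \cite{BHC}. Hence all $e^{A(t)}$ lie in $\mathcal K\Gamma_L$ for a compact set $\mathcal K\subset L$. By Proposition \ref{stepII}, $\mu_N$ is a probability measure.

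The measure $\omega$ is non-zero and only increases with $C$. Fix $p_0\in\Omega'$ in its support and a representative $g_0\in G$ of $\beta(p_0)$. Choose $\zeta,\varphi\geq0$ positive on such large compact sets that $f(g_0l\Gamma,y(p_0))>0$ for all $l\in\mathcal K$. Then $\Psi$ is positive on $\mathcal K$, hence bounded below there. Therefore $\sum_x\varphi(x/T)\gg T^a\tau^b$, which gives $\cN(T)\gg T^a\tau^b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}(2)]
The identity component of $\bR\cap\oo\bZ$ is a central $\Q$-torus of $\oo\bZ$. It is $\Q$-anisotropic. Otherwise the determinant on a weight space of its split part would be a non-trivial $\Q$-character of $\oo\bZ$. So the hypothesis of (1) holds, and this torus lies in $\oo\bH$. In particular $e^{A(t)}\in\oo H$.

Let $\mathfrak h'$ be the image of $\Lie H$ in $\End W^0$. It is a $\Q$-representation of $\oo\bH$, so $\Ad e^{A(t)}$ has determinant one on it. These operators are diagonalizable with positive eigenvalues. By Proposition \ref{torus} they are bounded as $t\to\infty$. So they act trivially on $\mathfrak h'$. This means that $[A(t),\Lie H]\subset\Lie N$, so $e^{A(t)}$ commutes with $H$ modulo $N$. Consequently
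\[
\beta(r,h)=\beta_0(r)h,\qquad\text{where }\beta_0(r):=\lim_{t\to\infty}\sigma(t+r)e^{-A(t)}N,
\]
and $\beta(r,h)e^{A(s)}\mu_N=\beta_0(r)e^{A(s)}h\mu_N$ for $s\in\R^I$. The measure $h\mu_N$ depends only on $h\Gamma_0$, since $\Gamma_0$ normalizes $N$. Both $\nu$ and $\chi$ are invariant under left translation by $e^{A(s)}\in\oo H$. So \eqref{Psi} gives $\Psi(e^{A(s)})=\Psi(1)$.

The main term in Theorem \ref{main}(2) is therefore independent of $T$. The normalized counting measures converge to a Radon measure $\mu_\infty$, which is non-zero by (1). Replacing $T$ by $sT$ shows that $\mu_\infty(sE)=s^a\mu_\infty(E)$. So for any norm the ball of radius $s$ has measure $cs^a$ with $c>0$, and spheres are null. Hence $\cN(T)\sim cT^a\tau^b$.
\end{proof}

\section{Examples and Applications}\label{secEx}

\subsection{Integral points on closed orbits}

\begin{proof}[Proof of Corollary \ref{closed}]
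Take an arithmetic subgroup $\Gamma\leq G$ preserving the integral structure. By \cite[Theorem 6.9]{BHC}, $\bX(\Z)$ is a finite union of $\Gamma$-orbits. Stabilizers are reductive by Matsushima's criterion. Apply Theorem \ref{large}(2) to each infinite orbit, with $\bR$ the connected stabilizer, and add the results. Finite orbits contribute constants.

If $\bR$ contains a maximal torus, its centralizer lies in that torus. If $\bR$ is symmetric, let $\Lie\bG=\mathfrak r\oplus\mathfrak p$ be the eigenspace decomposition of the involution, which preserves the centralizer of $\mathfrak r$. Suppose $Y\in\mathfrak p$ commutes with $\mathfrak r$. Then $[Y,\mathfrak p]\subset\mathfrak r$ is orthogonal to $\mathfrak r$ for the Killing form, hence zero. So $Y$ is central and $Y=0$.
\end{proof}

\subsection{Orbits without a classical asymptotic}

\begin{proof}[Proof of Theorem \ref{example}]
Let $K=\Q(\alpha)$, let $\alpha_1=\alpha,\alpha_2,\dots,\alpha_k$ be the conjugates of $\alpha$, and let $\ell_i$ be the column vector $(1,\alpha_i)$. Take a quaternion algebra $\mathcal D$ over $K$ that splits at the first real place and ramifies at the other real places. The elements of reduced norm one in an order form a lattice $\Lambda$ in $\SL_2(\R)$. For the Frobenius norm, the hyperbolic lattice point theorem (see \cite{DRS,EM}) gives
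\[
n(x):=\#\{\delta\in\Lambda:\|\delta\|^2\leq x\}\sim c_0x,\qquad c_0>0.
\]
Since $\|\delta\|^2\geq2$, we also have $n(x)\ll x_+:=\max(x,0)$ for all $x$. Put
\[
\bG:=\SL_2\times\mathrm{Res}_{K/\Q}\SL_1(\mathcal D),\quad\Gamma:=\SL_2(\Z)\times\Lambda,\quad\bV:=\mathcal D^2,\quad v:=(1,\alpha).
\]
The first factor acts on columns and the second by left multiplication.

Over $\C$ the components of $(g,\delta)v$ are the tensors $g\ell_i\otimes\delta_i$, with $\delta_i\in\SL_2(\C)$. Taking determinants recovers the squares of the coordinates of $g\ell_i$. So a bound for $(g,\delta)v$ bounds $g$, and then $\delta$. The orbit map is therefore proper, the orbit is closed, and the stabilizer is finite. The stabilizer in $\Gamma$ is $\{\pm(1,1)\}$.

Use the Euclidean norm built from the Frobenius norm at the first place and the quaternion norm at the others. With $Q(\gamma):=\sum_{i\geq2}\|\gamma\ell_i\|^2$ we get
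\[
\cN(T)=\frac12\sum_{\gamma\in\SL_2(\Z)}n\Big(\frac{T^2-Q(\gamma)}{\|\gamma\ell_1\|^2}\Big).
\]
We compare this with
\[
P(T):=\sum_{\gamma\in\SL_2(\Z)}\frac{(T^2-Q(\gamma))_+}{\|\gamma\ell_1\|^2}.
\]
Only $\gamma$ with $\|\gamma\ell_2\|\leq T$ contribute. For these, $\|\gamma\ell_1\|\geq|\alpha_1-\alpha_2|/T$. For $R\geq1$,
\[
\#\{\gamma:\ \|\gamma\ell_1\|\leq R/T,\ \|\gamma\ell_2\|\leq T\}\ll R .
\]
Indeed, thicken each $\gamma$ on the left by a small neighbourhood of the identity. This bounds the count by a constant times the volume of the same region with doubled radii. A right translation that rescales $\ell_1$ and $\ell_2$ moves that region into a norm ball of radius $O(\sqrt R)$, whose volume is $O(R)$.

By dyadic summation, the terms with $\|\gamma\ell_1\|>R/T$ contribute $O(T^4/R)$ to both $\cN(T)$ and $P(T)$. There are $O(R)$ other terms, and in each the argument of $n$ is $O(T^4)$. Letting $T$ and then $R$ tend to infinity, we obtain
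\[
\cN(T)=\tfrac{c_0}{2}P(T)+o(T^4),\qquad\cN(T)\ll T^4 .
\]

Suppose $k=2$. A suitable unit of norm one in $\Z[\alpha]$ gives $\gamma_0\in\SL_2(\Z)$ and $\eta>1$ with $\gamma_0\ell_1=\eta^{-1}\ell_1$ and $\gamma_0\ell_2=\eta\ell_2$. The substitution $\gamma\mapsto\gamma\gamma_0$ shows that $P(\eta T)=\eta^4P(T)$. So $P(T)/T^4$ is a positive continuous periodic function of $\log T$. The second distributional derivative of $x\mapsto P(\sqrt x)$ is a purely atomic measure. Hence $P(T)$ is not a constant multiple of $T^4$. This proves (1).

For any $k$, let $s(T)$ be the length of a shortest non-zero vector of the unimodular lattice
\[
\{(T(p+q\alpha),\ q/T):\ p,q\in\Z\}.
\]
The rows of any $\gamma$ give a basis of this lattice, and every basis contains a vector of length at least $1/s(T)$. Since $q(\alpha_1-\alpha_2)=(p+q\alpha_1)-(p+q\alpha_2)$, the basis given by a contributing $\gamma$ has length $\ll T\|\gamma\ell_1\|$. So $T\|\gamma\ell_1\|\gg1/s(T)$, and the tail estimate above gives
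\[
\cN(T)\ll s(T)\,T^4 .
\]
Conversely, a reduced basis yields $\gamma$ with $\|\gamma\ell_1\|\ll1/(s(T)T)$ and $Q(\gamma)\ll T^2/s(T)^2$. This single term shows that, for a large constant $C$,
\[
\cN(CT/s(T))\gg T^4 .
\]
Now $\alpha$ has bounded partial quotients exactly when $s(T)\gg1$, which proves (2). Roth's theorem for $\alpha$ says exactly that $s(T)\gg T^{-\ep}$ for every $\ep>0$. By the last two displays, it is equivalent to $\cN(T)\gg T^{4-\ep}$ for every $\ep>0$.
\end{proof}

\end{document}
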